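\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}\newcommand{\OO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\BB}{\mathcal B}\newcommand{\KK}{\mathcal K}
\newcommand{\be}{\mathbf e}\newcommand{\bw}{\mathbf w}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}\newcommand{\de}{\delta}\newcommand{\De}{\Delta}
\newcommand{\vp}{\varphi}\newcommand{\vt}{\vartheta}\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}\newcommand{\db}{\overline\partial}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Or}{\operatorname{O}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
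\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\title[Massey products and hyperbolic manifolds]{Universal Massey products on abelian varieties and theta series of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute universal Massey products between line bundles on abelian varieties of any dimension, and show that they are exactly the Kudla--Millson theta series of cycles in arithmetic hyperbolic manifolds. Products with constant arguments give Kudla's higher genus analogues of Hecke's indefinite theta series. We find all linear relations between the latter series.
\end{abstract}
\maketitle

\centerline{\sc Introduction}

\medskip

Massey products record information about a dg-algebra that its cohomology ring forgets. The cohomology of line bundles on abelian varieties has canonical bases, so one can look for Massey products defined on all members of a universal family at once. Following an observation of \cite{P1}, Pasol and Polishchuk \cite{PP} proved that on elliptic curves such universal triple products give precisely Hecke's indefinite theta series of weight $1$. They hoped for a geometric theory of indefinite theta series comparable to that of the definite ones, and singled out Hecke's problem \cite{He} of finding all linear relations. In this paper we answer both the question of what universal Massey products compute and Hecke's question, in every dimension.

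On a $g$-dimensional abelian variety the nonzero powers of an ample bundle have cohomology in degrees $0$ and $g$, so the first Massey product has order $g+2$. We study it on the universal principally polarized abelian variety, and also on its analogue with real multiplication by a totally real field $F$. We allow the coordinates of the argument to be homogeneous polynomials of degree $k\ge0$ in theta constants. Our main result says that {\it the modular forms so obtained are exactly the Kudla--Millson theta series of $g$-cycles in arithmetic hyperbolic manifolds of dimension $g+k$} (Theorems \ref{thm1} and \ref{thm2}). The manifolds here are all those defined by quadratic forms over $F$, compact or not. The setting of \cite{PP} is $F=\Q$, $g=1$, $k=0$, where the manifolds are circles. Already for elliptic curves the next two values of $k$ bring in modular and Shimura curves, and Bianchi manifolds.

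For $k=0$ we get the series of weight $(g+1)/2$ that Kudla \cite{K} attached to closed hyperbolic $g$-manifolds, through an explicit formula involving volumes of hyperbolic simplices. We prove that all linear relations between Kudla's series come from rational isometries (Theorem \ref{thm3}). This determines the space of universal products with constant arguments. In particular, on the universal principally polarized abelian variety this space is nonzero if and only if $g\le3$.

Unlike \cite{PP}, we do not use mirror symmetry. We show that the Kudla--Millson form, regarded as a form on the product of a hyperbolic space with an abelian variety, contains all the homotopies defining a Massey product. The bar complex of theta functions then becomes a complex of right-angled simplices (orthoschemes), and a Voronoi decomposition turns any homology class into a cycle of this complex. The proof of Theorem \ref{thm3} is arithmetic and independent of this construction.

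Several ingredients have a history. The product of order $g+2$ and its relation to the bar complex appear in \cite{P3}. Fukaya \cite{F} related higher products on abelian varieties to indefinite theta functions. Integrals of the Kudla--Millson form over simplices were studied by Funke and Kudla \cite{FK}, Livinskyi and Roehrig (see \cite{Roe}), and its description through a Gaussian Thom form is a case of \cite{Br}. Polygons with fixed slopes are related to orthoschemes in \cite{BG}, and the use of orthoschemes to study Voronoi cells goes back to Rogers \cite{Rog}. For $g=1$, Theorem \ref{thm3} is close to the classical theory of dihedral forms; the problem in this case is discussed in \cite{P2}.

\smallskip\noindent
{\it Notation.} We fix $g\ge1$ and a totally real field $F$ with ring of integers $\OO$, different $\mathfrak d$ and a distinguished real place $\sigma_0$. We write $a\gg0$ for totally positive elements and matrices. The variable $\tau=(\tau_\sigma)$ runs through the product of Siegel half-spaces of genus $g$ indexed by the real places, and $Y_\sigma=\operatorname{Im}\tau_\sigma$. We put $\be(z)=\exp(2\pi i\operatorname{Tr}_{F/\Q}z)$ for $z\in F\otimes\C$, and $q^T=\be(\frac12\tr(\tau T))$. Let $V$ be a quadratic space, $x\in V^g$, $v\in V$ and $m\in F^g$. Then $(x,x)$ is the Gram matrix, $(x,v)$ is the vector with entries $(x_i,v)$, and $vm=(m_1v,\dots,m_gv)$. We set $V_\R=V\otimes_{F,\sigma_0}\R$.

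\section{Definitions and results}

\subsection{Theta series of hyperbolic manifolds}\label{theta-sec}

A quadratic space over $F$ is called {\it positive} if it is positive definite at all real places. It is called {\it Lorentzian} if it has signature $(p,1)$ at $\sigma_0$ and is positive definite at the other real places. For $F\neq\Q$ a Lorentzian space is anisotropic. We always equip a Lorentzian space $V$ with a component $C$ of the cone $\{z\in V_\R:(z,z)<0\}$. Then $\HH(V)=C/\R_{>0}$ is the hyperbolic $p$-space. For $z_i\in C$ we denote by $[z_0,\dots,z_j]$ the image in $\HH(V)$ of the affine simplex with these vertices. The subgroup of $\SO(V)$ preserving $C$ is denoted $\SO^+(V)$.

Let $\cS(V)$ be the space of functions on $V^g$ that are supported on a lattice and periodic under a sublattice. Equivalently, these are the Schwartz functions on the finite adelic points of $V^g$. For a positive space $W$ and $\psi\in\cS(W)$ we set
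$$\theta_W(\psi)=\sum_{y\in W^g}\psi(y)q^{(y,y)}.$$
The series with $\dim W=1$ are called {\it theta constants}. Since $W$ can be diagonalized, homogeneous polynomials of degree $k$ in theta constants are the same as finite sums of series $\theta_W(\psi)$ with $\dim W=k$. More generally, if $V=V'\oplus W$ is an orthogonal sum with $W$ positive, we define the partial summation
$$\pi_{V'}:\cS(V)\to\cS(V'),\qquad \pi_{V'}\vp(x')=\sum_{y\in W^g}\vp(x'+y)q^{(y,y)}.$$
It depends on $\tau$, and $\pi_{V''}\pi_{V'}=\pi_{V''}$ for $V''\subset V'$.

Consider the following forms on $\R^g$ with integral $1$:
$$\mu_\sigma(s)=\det(2Y_\sigma)^{1/2}\exp(-2\pi\, s\cdot Y_\sigma s)\,ds_1\wedge\dots\wedge ds_g,\qquad \mu=\mu_{\sigma_0}.$$
For a Lorentzian space $V$ and $x\in V_\R^g$ define $s_x:\HH(V)\to\R^g$ by $s_x(z)=-(x,z)/|(z,z)|^{1/2}$. The {\it Kudla--Millson form} of $\vp\in\cS(V)$ is the closed $g$-form
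$$\theta_V(\vp)=\sum_{x\in V^g}\vp(x)q^{(x,x)}s_x^*\mu$$
on $\HH(V)$. The series converges with all derivatives, because the majorant $(v,v)+2(v,z)^2/|(z,z)|$ is positive definite on $V_\R$. Only tuples $x$ of rank $g$ contribute to it. For a Lorentzian subspace $V'\subset V$ we clearly have
\begin{equation}\label{res-eq}
\theta_V(\vp)|_{\HH(V')}=\theta_{V'}(\pi_{V'}\vp).
\end{equation}

For $V$ positive or Lorentzian, and $\ga$ in the metaplectic cover of $\Sp_{2g}(F)$, one has the transformation law (see \cite{KM1}, \cite{KM3})
\begin{equation}\label{weil-eq}
\theta_V(\vp)|\ga=\theta_V(\rho_V(\ga)\vp).
\end{equation}
Here the slash operator has parallel weight $\frac12\dim V$, and $\rho_V$ is the Weil representation on $\cS(V)$. Every $\vp$ is fixed by a congruence subgroup, and $\rho_{V'\oplus W}=\rho_{V'}\otimes\rho_W$.

\begin{defi}
Let $\Ga\subset\SO^+(V)$ be a torsion-free arithmetic subgroup fixing $\vp$, and let $X=\Ga\backslash\HH(V)$. A {\it Kudla--Millson period} is a function of $\tau$ of the form $\int_Z\theta_V(\vp)$ with $Z\in H_g(X,\C)$. We denote by $\KK_p$ the span of these periods over all Lorentzian spaces of dimension $p+1$ and all $\vp$, $\Ga$, $Z$.
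\end{defi}

By \cite{KM1} and \cite{KM3}, the Fourier coefficients of a period are the intersection numbers of $Z$ with special cycles, which are combinations of totally geodesic submanifolds of codimension $g$.

Suppose now that $p=g$ and $V$ is anisotropic, so that $X$ is closed, and orient $\HH(V)$. If $(x,x)\gg0$, then $s_x$ is a diffeomorphism; let $\eps(x)=\pm1$ be its degree. For any other $x$ of rank $g$, the reflection fixing $x$ preserves $s_x$ and reverses the orientation, so $\int s_x^*\mu=0$. Unfolding, we obtain {\it Kudla's series} \cite{K}, which we normalize so that it does not depend on $\Ga$:
$$\Theta_V(\vp)=\frac1{\vol X}\int_X\theta_V(\vp)=\frac1{\vol X}\sum_{x\in\Ga\backslash V^g,\ (x,x)\gg0}\eps(x)\vp(x)q^{(x,x)}.$$
For $F=\Q$ and $g=1$ these are Hecke's series of real quadratic fields. For $\ga\in\Or(V)$ we have $\eps(\ga x)=\eps(\ga)\eps(x)$, where $\eps(\ga)=\det\ga$ if $\ga C=C$ and $\eps(\ga)=-\det\ga$ otherwise. Hence
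\begin{equation}\label{obvious-eq}
\Theta_V(\psi\circ\ga-\eps(\ga)\psi)=0\qquad\text{for }\psi\in\cS(V),\ \ga\in\Or(V).
\end{equation}

\subsection{Massey products on a single abelian variety}

Let
$$A=A_\tau=(F\otimes\C)^g/(\tau\OO^g+(\mathfrak d^{-1})^g).$$
For $F=\Q$ this is an arbitrary principally polarized abelian variety of dimension $g$. For $a\in\OO$ let $L(a)$ be the line bundle on $A$ whose sections satisfy
$$f(\zeta+\tau m+n)=\be(-\tfrac a2\,m\cdot\tau m-a\,m\cdot\zeta)f(\zeta),\qquad m\in\OO^g,\ n\in(\mathfrak d^{-1})^g.$$
Then $L(a)\otimes L(a')=L(a+a')$. If $a\ne0$ is negative at exactly $r$ real places, the cohomology of $L(a)$ is concentrated in degree $gr$ and has dimension $|N_{F/\Q}a|^g$ (see \cite{M}, \S16).

Fix $\de\in\OO$ with $\de\gg0$. By a {\it $j$-sequence} we mean a sequence $\la=(\la_0,\dots,\la_j)$ in $\OO$ such that each $\la_i$ is negative at $\sigma_0$ and positive at the other places, and
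$$\la_0\ll\la_1\ll\dots\ll\la_j\ll\la_{j+1}:=\de.$$
Put $a_0=\la_0$ and $a_i=\la_i-\la_{i-1}$ for $1\le i\le j+1$. Let $\partial_i\la$ be the sequence with $\la_i$ omitted. Define the sheaves
$$\BB_j=\bigoplus_\la L(a_0)\otimes H^0(L(a_1))\otimes\dots\otimes H^0(L(a_{j+1})),\qquad\BB_{-1}=L(\de),$$
where $\la$ runs through $j$-sequences. For $0\le i\le j$, multiplication of the factors $i$ and $i+1$ is a map $b_i$ from the summand of $\la$ to that of $\partial_i\la$. The bar differential $b=\sum(-1)^ib_i$ makes $\BB_\bullet$ a complex. For $j\ge0$ the only nonzero cohomology of $\BB_j$ is
$$B_j=H^g(\BB_j)=\bigoplus_\la H^g(L(a_0))\otimes H^0(L(a_1))\otimes\dots\otimes H^0(L(a_{j+1})).$$

\begin{defi}
A {\it Massey system} is an element $c=(c_\la)\in B_g$ with $bc=0$. Represent it by a $\db$-closed $(0,g)$-form $c^{(g)}$ with values in $\BB_g$. Choose successively $(0,j)$-forms $c^{(j)}$ with values in $\BB_j$ such that
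\begin{equation}\label{def-eq}
\db c^{(j-1)}=-bc^{(j)},\qquad j=g,\dots,1.
\end{equation}
The {\it Massey product} of $c$ is $MP(c)=bc^{(0)}\in H^0(L(\de))$.
\end{defi}

The first equation in \eqref{def-eq} is solvable because $bc=0$. The vanishing of $H^i(\BB_j)$ for $i<g$ and $j\ge0$ shows that the others are solvable too, and that $MP(c)$ does not depend on the choices. Up to sign, this is the usual Massey product of order $g+2$, applied to a tensor.

For $F=\Q$ and $g=1$ this contains the product considered in \cite{PP}, where the class of degree $1$ is written in the middle. Indeed, let $\sum x\otimes\xi\otimes y$ be a Massey system in the sense of \cite{PP}, for bundles of the form $L(a)$. Then $\sum(\xi\otimes y\otimes x-\xi\otimes x\otimes y)$ is a Massey system in our sense with the same product.

\subsection{Universal Massey products}

For $a\neq0$ in $\OO$ let $S_a$ be the space of $\OO^g$-periodic functions on $F^g$ supported on $a^{-1}\OO^g$. Write $\zeta=\tau\alpha+\beta$ with $\alpha,\beta\in(F\otimes\R)^g$. We identify $(0,*)$-forms with differential forms modulo the ideal generated by the components of $d\zeta$. For $\vp\in S_a$ set
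$$\vt_a(\vp)=\sum_{x\in F^g}\vp(x)\,\be(\tfrac a2\,x\cdot\tau x+a\,x\cdot\zeta)\bigwedge_{\sigma:\ \sigma a<0}\mu_\sigma\big(|\sigma a|^{1/2}(\sigma x+\alpha_\sigma)\big).$$
This is a $\db$-closed form with values in $L(a)$. For $a\gg0$ it is a classical theta function.

Let us compute the Serre pairing of $\vt_a(\vp)$ with $\vt_{-a}(\vp')$. Integration over $\beta$ leaves only the diagonal terms of the double series, and then the integral over $\alpha$ unfolds. The result is a nonzero constant times $\sum_{x\bmod\OO^g}\vp(x)\vp'(x)$. Comparing dimensions, we see that $\vt_a$ identifies $S_a$ with the cohomology of $L(a)$. The characteristic functions $1_t$ of the cosets $t\in(a^{-1}\OO/\OO)^g$ form its {\it canonical basis}.

\begin{defi}
A {\it universal Massey system of degree $k$} is a family $c(\tau)$ of Massey systems on all the $A_\tau$, involving finitely many sequences $\la$, whose coordinates in the canonical bases are homogeneous polynomials of degree $k$ in theta constants. The {\it coefficients} of its Massey product are the functions $MP(c)_t$ of $\tau$ defined by
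$$MP(c)=\sum_{t\in(\de^{-1}\OO/\OO)^g}MP(c)_t\,\vt_\de(1_t).$$
\end{defi}

Thus the systems of degree $0$ are those with constant coordinates, as in \cite{PP}.

\subsection{Formulation of the results}

For a $j$-sequence $\la$ let $U_\la$ be the Lorentzian space with orthogonal basis $e_0,\dots,e_{j+1}$, where $(e_i,e_i)=a_i$ and $e_0\in C$. Put $v_i=e_0+\dots+e_i$ and $u=v_{j+1}$, so that
\begin{equation}\label{gram-eq}
(v_i,v_l)=\la_i\quad\text{for }i\le l,\qquad (u,u)=\de.
\end{equation}
The space $V_\la=u^\perp$ is Lorentzian of dimension $j+1$. For $i\le j$ both $v_i$ and its projection $\bar v_i=v_i-(\la_i/\de)u$ to $V_\la$ lie in $C$. We obtain a simplex
$$\De_\la=[\bar v_0,\dots,\bar v_j]\subset\HH(V_\la).$$
We identify $U_{\partial_i\la}$ with the span of the $v_l$, $l\neq i$. Then $\De_{\partial_i\la}$ is the $i$-th face of $\De_\la$.

The summand of $B_j$ corresponding to $\la$ is identified with
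$$S_\la=S_{a_0}\otimes\dots\otimes S_{a_{j+1}}\subset\cS(U_\la).$$
For $c_\la\in S_\la$ and $t\in(\de^{-1}\OO/\OO)^g$ we define $c_{\la,t}\in\cS(V_\la)$ by $c_{\la,t}(x)=c_\la(x+ut)$.

\begin{thm}\label{thm1}
Let $c$ be a universal Massey system of degree $k$. Then each coefficient $MP(c)_t$ is a holomorphic cusp form of weight $(g+k+1)/2$ and belongs to $\KK_{g+k}$. If $k=0$, then
$$MP(c)_t=\sum_{\la:\ V_\la\ \mathrm{anisotropic}}\vol(\De_\la)\cdot\Theta_{V_\la}(c_{\la,t}),$$
where $\HH(V_\la)$ is oriented by the simplex $\De_\la$.
\end{thm}

The converse holds as well.

\begin{thm}\label{thm2}
For every $k\ge0$ and $f\in\KK_{g+k}$ there exist a positive integer $\de$ and a universal Massey system $c$ of degree $k$ such that $f=MP(c)_0$.
\end{thm}

Our third result says that \eqref{obvious-eq} is a complete list of relations.

\begin{thm}\label{thm3}
Let $V_1,\dots,V_r$ be pairwise non-isometric anisotropic Lorentzian spaces of dimension $g+1$, and let $\vp_i\in\cS(V_i)$. Then $\sum_i\Theta_{V_i}(\vp_i)=0$ if and only if each $\vp_i$ is a finite sum of functions $\psi\circ\ga-\eps(\ga)\psi$ with $\psi\in\cS(V_i)$ and $\ga\in\Or(V_i)$.
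\end{thm}

It matters here that the signature is fixed. For instance, Hecke's form $\eta^2$ is both an indefinite and a definite binary theta series. For identities between theta lifts of characters of different orthogonal groups, see \cite{E}.

\begin{cor}\label{cor}
The span of the coefficients of universal Massey products of degree $0$ is isomorphic to
$$\bigoplus_V\ \cS(V)/\langle\psi\circ\ga-\eps(\ga)\psi\rangle,$$
where $V$ runs through the isometry classes of anisotropic Lorentzian spaces of dimension $g+1$. This span is zero if and only if $F=\Q$ and $g\ge4$.
\end{cor}

\section{Calculations}

We first compute the Massey product of an arbitrary system on a single abelian variety. Thus $\tau$ is fixed until section \ref{thm1-sec}.

\subsection{Connection with the Kudla--Millson form}

Let $U$ be a Lorentzian space and $\vp\in\cS(U)$. We call $v\in U$ {\it adapted} to $\vp$ if $(v,v)\in\OO$, $\vp(x+vm)=\vp(x)$ for all $m\in\OO^g$, and $(x,v)\in\OO^g$ on the support of $\vp$. For example, $S_\la$ consists of the functions to which all of $v_0,\dots,v_j,u$ are adapted. For an adapted vector $v$ we define a $g$-form in the variables $(z,\zeta)$, again modulo $d\zeta$, by
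$$\om(\vp,v)=\sum_{x\in U^g}\vp(x)\,q^{(x,x)}\,\be((x,v)\cdot\zeta)\,\mu\big(s_{x+v\alpha_{\sigma_0}}(z)\big).$$
Note that $\om(\vp,0)=\theta_U(\vp)$. At the other extreme, if $U=Fv$ and $v\in C$, then $\om(\vp,v)=\vt_{(v,v)}(\vp)$.

\begin{lem}\label{omega-lem}
(i) The form $\om(\vp,v)$ descends to a form on $\HH(U)\times A$ with values in $L((v,v))$. It is closed under $d_{\HH(U)}+\db$.

(ii) If $U'\subset U$ is a Lorentzian subspace containing $v$, the restriction of $\om(\vp,v)$ to $\HH(U')\times A$ is $\om(\pi_{U'}\vp,v)$.

(iii) Let $U=U'\oplus Fe$ with $a=(e,e)\gg0$ in $\OO$, and let $v'\in U'$ be adapted to $\vp'\in\cS(U')$. For $\psi\in S_a$, the restriction of $\om(\vp'\otimes\psi,v'+e)$ to $\HH(U')\times A$ is $\om(\vp',v')\,\vt_a(\psi)$.
\end{lem}

\begin{proof}
Translation of $\zeta$ by $(\mathfrak d^{-1})^g$ changes no term. Translation by $\tau m$ replaces $\alpha$ with $\alpha+m$, and the substitution $x\mapsto x-vm$ then produces the factor of automorphy of $L((v,v))$. Each term is a closed form times a holomorphic function of $\zeta$. This proves (i). On $\HH(U')$ the map $s_x$ depends only on the projection of $x$ to $U'$. Summing first over the complementary component of $x$, we get (ii) and (iii).
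\end{proof}

We integrate over simplices in $\HH(U)$ by writing the differentials along the simplex first. For an $i$-simplex $\De$, Stokes' formula and (i) give
\begin{equation}\label{stokes-eq}
(-1)^{i+1}\,\db\int_\De\om(\vp,v)=\int_{\partial\De}\om(\vp,v).
\end{equation}

\subsection{Double products}

\begin{lem}\label{double-lem}
Let $\la$ be a $j$-sequence with $j\ge1$. The map $b_i:S_\la\to S_{\partial_i\la}$ is the partial summation $\pi_{U_{\partial_i\la}}$.
\end{lem}

\begin{proof}
Put $v=e_i+e_{i+1}$. We have to show that $\vt_{a_i}(\vp)\vt_{a_{i+1}}(\psi)$ is cohomologous to $\vt_{a_i+a_{i+1}}(\pi_{Fv}(\vp\otimes\psi))$. For $i\geq1$ the two are equal: this is the classical multiplication formula, obtained by splitting the plane $Fe_i\oplus Fe_{i+1}$ into $Fv$ and its orthogonal complement. For $i=0$, Lemma \ref{omega-lem} shows that they are the restrictions of $\om(\vp\otimes\psi,v_1)$ to the points $v_0$ and $v_1$. It remains to apply \eqref{stokes-eq} to the segment $[v_0,v_1]$.
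\end{proof}

For a system of degree $0$ with a single component $c_\la$, the lemma shows that $bc=0$ means the following: each $c_{\la,t}$ changes sign under the reflections in the walls of $\De_\la$. This is the condition found in \cite{PP}. It forces these reflections to generate a discrete group, which is very restrictive for $g\geq2$. For this reason we need sums over several sequences.

\subsection{The product of order $g+2$}

\begin{prop}\label{main-prop}
For every Massey system $c$ on $A_\tau$ one has
$$MP(c)_t=\sum_\la\int_{\De_\la}\theta_{V_\la}(c_{\la,t}).$$
\end{prop}

\begin{proof}
For $i\le g$ and $\vp_l\in S_{a_l}$ set
$$f_i(\vp_0,\dots,\vp_i)=\int_{[v_0,\dots,v_i]}\om(\vp_0\otimes\dots\otimes\vp_i,v_i),$$
where $\om$ is formed on the span of $e_0,\dots,e_i$. This is a $(0,g-i)$-form with values in $L(\la_i)$, and $f_0=\vt_{a_0}$. Let us apply \eqref{stokes-eq}. On the face omitting $v_l$ with $l<i$ we use Lemmas \ref{omega-lem}(ii) and \ref{double-lem}. On the face omitting $v_i$ we use Lemma \ref{omega-lem}(iii). We obtain
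\begin{align*}
(-1)^{i+1}\db f_i(\vp_0,\dots,\vp_i)={}&\sum_{l=0}^{i-1}(-1)^lf_{i-1}(\vp_0,\dots,\vp_l\cdot\vp_{l+1},\dots,\vp_i)\\
&+(-1)^if_{i-1}(\vp_0,\dots,\vp_{i-1})\,\vt_{a_i}(\vp_i),
\end{align*}
where the dot is the product in cohomology.

For $i\le j$ let $F_i=f_i\otimes\mathrm{id}$ be the resulting map from $B_j$ to $(0,g-i)$-forms with values in $\BB_{j-i}$. The above identity is equivalent to
$$(-1)^{i+1}\db F_i=F_{i-1}b+(-1)^ibF_{i-1},$$
since the terms containing $\vp_l\cdot\vp_{l+1}$ with $l\ge i$ cancel on the right. As $bc=0$, the forms $c^{(g-i)}=F_ic$ satisfy \eqref{def-eq}. By Lemma \ref{omega-lem}(iii),
\begin{equation}\label{MP-eq}
MP(c)=bF_gc=\sum_\la\int_{[v_0,\dots,v_g]}\om(c_\la,u).
\end{equation}

Next we move the simplices into $\HH(V_\la)$. Let $\Pi_\la$ be the prism given by the linear homotopy in $C$ from $[v_0,\dots,v_j]$ to $\De_\la$. Its side faces are the prisms $\Pi_{\partial_i\la}\subset\HH(U_{\partial_i\la})$. For fixed $\zeta$ the form $\om(c_\la,u)$ on $\HH(U_\la)$ is closed. Hence replacing $[v_0,\dots,v_g]$ by $\De_\la$ changes \eqref{MP-eq} by
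$$\pm\sum_{\la,i}(-1)^i\int_{\Pi_{\partial_i\la}}\om(b_ic_\la,u)=\pm\sum_\kappa\int_{\Pi_\kappa}\om((bc)_\kappa,u)=0,$$
where $\kappa$ runs through $(g-1)$-sequences. Finally, with respect to $U_\la=V_\la\oplus Fu$ we have $c_\la=\sum_tc_{\la,t}\otimes1_t$. By Lemma \ref{omega-lem}(iii) with $v'=0$, the restriction of $\om(c_\la,u)$ to $\HH(V_\la)$ is $\sum_t\theta_{V_\la}(c_{\la,t})\vt_\de(1_t)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{thm1-sec}

Fix a universal system $c$ of degree $k$ and an index $t$, and put $p=g+k$. By definition we can write
$$c_{\la,t}=\sum_{\nu:\ \la^\nu=\la}\pi_{V_\la}\phi_\nu,\qquad\phi_\nu\in\cS(V_\nu),\quad V_\nu=V_{\la^\nu}\oplus W_\nu.$$
Here $\nu$ runs through a finite set, the $\la^\nu$ are $g$-sequences, the $W_\nu$ are positive spaces of dimension $k$, and the $\phi_\nu$ do not depend on $\tau$. Put $\De_\nu=\De_{\la^\nu}$. Proposition \ref{main-prop} and \eqref{res-eq} give
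\begin{equation}\label{chain-eq}
MP(c)_t=\sum_\nu\int_{\De_\nu}\theta_{V_\nu}(\phi_\nu).
\end{equation}
By Lemma \ref{double-lem}, the condition $bc=0$ implies that for all $\tau$ and every $(g-1)$-sequence $\kappa$,
\begin{equation}\label{cycle-eq}
\sum_{\nu,i:\ \partial_i\la^\nu=\kappa}(-1)^i\pi_{V_\kappa}\phi_\nu=0.
\end{equation}

\begin{lem}\label{cusp-lem}
For any family $(\phi_\nu)$ satisfying \eqref{cycle-eq}, the right-hand side of \eqref{chain-eq} is a holomorphic cusp form of weight $(p+1)/2$. So is every element of $\KK_p$.
\end{lem}

\begin{proof}
For a symmetric matrix $T$ and a Schwartz $g$-form $\mu'$ on $\R^g$ put
$$a_T(\mu')=\sum_\nu\ \sum_{x\in V_\nu^g,\ (x,x)=T}\phi_\nu(x)\int_{\De_\nu}s_x^*\mu'.$$
The sum converges: for fixed $T$, the majorant shows that the size of $x$ is $O(1+|s_x(z)|)$, uniformly for $z\in\De_\nu$. The right-hand side of \eqref{chain-eq} equals $\sum_Ta_T(\mu)q^T$.

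We claim that $a_T(\mu')$ depends only on $\int\mu'$. If this integral is zero, then $\mu'=d\mu''$ for a Schwartz form $\mu''$. On a face $\De_\kappa$ the map $s_x$ depends only on the projection $x'$ of $x$ to $V_\kappa^g$. So Stokes' formula expresses $a_T(\mu')$ as a combination of the integrals $\int_{\De_\kappa}s_{x'}^*\mu''$. The factor in front of such an integral is the coefficient of $q^{T-(x',x')}$ in the value of the left-hand side of \eqref{cycle-eq} at $x'$. This is zero, which proves the claim. In particular, $a_T=a_T(\mu)$ does not depend on $\tau$, and our function is holomorphic.

Next we show that $a_T=0$ unless $T\gg0$. By the claim we may take $\mu'$ supported near $0$. So it suffices to find a neighborhood of $0$ disjoint from all the sets $s_x(\De_\nu)$, where $x$ has rank $g$, $(x,x)=T$ and $\phi_\nu(x)\neq0$. If $T$ is not semipositive at $\sigma_0$, we use the fact that for $s=s_x(z)$ the matrix $T+s\,{}^ts$ is semipositive, being the Gram matrix of the projection of $x$ to $z^\perp$. If $T$ is singular, choose $m\ne0$ in $F^g$ with $Tm=0$. Then $\sum m_ix_i$ is a nonzero isotropic vector in a fixed lattice, so $F=\Q$. Its majorant at $z$ is $2(m\cdot s_x(z))^2$, which is therefore bounded away from zero on the simplices.

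Finally, by \eqref{weil-eq} our function is modular for a congruence subgroup, and its transform under any $\ga$ is obtained by replacing $\phi_\nu$ with $\rho_{V_\nu}(\ga)\phi_\nu$. Applying \eqref{weil-eq} to the complement of $V_\kappa$ in $V_\nu$, we get
$$\pi_{V_\kappa}\rho_{V_\nu}(\ga)\phi_\nu=\rho_{V_\kappa}(\ga)\big((\pi_{V_\kappa}\phi_\nu)|\ga\big),$$
with the slash operator of weight $(k+1)/2$. So the new family again satisfies \eqref{cycle-eq}. Thus only totally positive $T$ occur in the expansion at any cusp.

The same proof applies to a period $\int_Z\theta_V(\vp)$. In that case the claim follows from Stokes' formula on $X$.
\end{proof}

Let $\langle\ ,\ \rangle$ be the Petersson product, normalized to be independent of the level.

\begin{lem}\label{lift-lem}
Let $V$ be a Lorentzian space of dimension $p+1$, let $\vp$ and $X$ be as in section \ref{theta-sec}, and let $f$ be a holomorphic cusp form of weight $(p+1)/2$. Then $\eta=\langle\theta_V(\vp),f\rangle$ is a closed harmonic $g$-form on $X$. If $\eta$ is exact, then $\eta=0$.
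\end{lem}

\begin{proof}
Harmonicity is due to Kudla and Millson (\cite{KM2}, Theorem 4.1). We recall the reason. In the Weil representation at $\sigma_0$, the Casimir operator of the orthogonal group is an affine function of that of $\Sp_{2g}$, with coefficients depending only on $g$ and $p+1$. This affine function kills holomorphic forms of weight $(p+1)/2$, as one sees from the invariant Gaussian of a definite space. Now apply Kuga's lemma. For closed $X$ the last assertion follows by Hodge theory.

Let $V$ be isotropic, so that $F=\Q$. For a given cusp write $V=\Q\ell\oplus W\oplus\Q\ell'$, where $\ell,\ell'$ are isotropic, $(\ell,\ell')=-1$, and $W$ is orthogonal to both. We use Rallis' formula (\cite{Ra}, Theorem I.1.1 and its proof). It says that the constant term at $\ell$ of the theta lift of a cusp form is the theta lift of the same form to $\Or(W)$, taken with the adelic Schwartz function obtained by restricting to $(\ell^\perp)^g$ and integrating along $\ell^g$.

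To compute this function at infinity we use the horospherical coordinates $(y,h)\in W_\R\times\R_{>0}$, given by $z=\ell'+y+\frac12((y,y)+h^2)\ell$. For $w\in W^g$ we have $s_{w+\ell m}(z)=(m-(w,y))/h$, and therefore
$$\int_{\R^g}s_{w+\ell m}^*\mu\ dm=(-1)^g\,(w_1,dy)\wedge\dots\wedge(w_g,dy)$$
(compare \cite{FM}). So the constant term of $\eta$ is a form in $dy$ with constant coefficients. It represents the class of $\eta$ on a horospherical torus, and hence vanishes if $\eta$ is exact. In that case $\eta$ is a cuspidal harmonic form. Such forms inject into $H^g(X,\C)$ by Borel's theorem (\cite{Bo}, Corollary 5.5), so $\eta=0$. When $W=0$ this last step is not needed, since $\eta$ is its own constant term.
\end{proof}

Now choose a quotient $X_\nu$ for each $\phi_\nu$. Let $\mathcal P\subset\KK_p$ be the span of the periods of the forms $\theta_{V_\nu}(\phi_\nu)$ over all classes in $H_g(X_\nu,\C)$. By Lemma \ref{cusp-lem} this is a finite-dimensional space of cusp forms, and we can write $MP(c)_t=f'+f$ with $f'\in\mathcal P$ and $f$ a cusp form orthogonal to $\mathcal P$. The forms $\eta_\nu=\langle\theta_{V_\nu}(\phi_\nu),f\rangle$ have zero periods, so they vanish by Lemma \ref{lift-lem}. Hence
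$$\langle f,f\rangle=\langle MP(c)_t,f\rangle=\sum_\nu\int_{\De_\nu}\eta_\nu=0,$$
and $MP(c)_t\in\KK_p$.

Let $k=0$. For an arbitrary cusp form $f$ consider the harmonic forms $\eta_\la=\langle\theta_{V_\la}(c_{\la,t}),f\rangle$, which have top degree. If $V_\la$ is isotropic, the quotient is noncompact, so $\eta_\la$ is exact and thus zero. Otherwise $\eta_\la$ is a constant multiple of the volume form, and the constant is $\langle\Theta_{V_\la}(c_{\la,t}),f\rangle$. So the two sides of the formula in the theorem are cusp forms having the same product with every $f$. \qed

\subsection{Proof of Theorem \ref{thm2}}

Consider a period $\int_Z\theta_V(\vp)$, where $\dim V=g+k+1$ and $Z\in H_g(\Ga\backslash\HH(V),\C)$. By an {\it orthoscheme} we mean a sequence $\bw=(w_0,\dots,w_j)$ of distinct vectors in $V\cap C$ such that
\begin{equation}\label{orth-eq}
(w_i,w_l)=(w_i,w_i)\qquad\text{for }i\le l.
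\end{equation}
The vector $w_{i+1}-w_i$ is nonzero and orthogonal to $w_i\in C$, so its norm is totally positive. Hence $(w_i,w_i)\ll(w_{i+1},w_{i+1})$. Faces of orthoschemes are orthoschemes, so they span a complex $O_\bullet$ with an action of $\Ga$. We stress that the vertices are vectors and not just points of $\HH(V)$; their norms will determine the degrees of line bundles.

\begin{lem}\label{vor-lem}
The class $Z$ is represented by a finite sum $\sum_\nu n_\nu\bw_\nu$ of orthoschemes that is a cycle in the complex of $\Ga$-coinvariants of $O_\bullet$.
\end{lem}

\begin{proof}
Choose a $\Ga$-orbit $P\subset V\cap C$. The Voronoi cells
$$\{z:\ -(z,y)\le-(z,y')\text{ for all }y'\in P\},\qquad y\in P,$$
form a locally finite covering of $\HH(V)$ by closed convex sets. Call their nonempty intersections {\it faces}. For a face $D$ let $P_D$ be the finite set of those $y$ whose cell contains $D$. At a relative interior point of $D$, the minimum of $-(z,y)$ is attained exactly on $P_D$. Hence $D$ spans the real points of the Lorentzian $F$-subspace
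$$V_D=\{v\in V:\ (v,y)=(v,y')\text{ for all }y,y'\in P_D\}.$$
All $y\in P_D$ have the same orthogonal projection $w_D$ to $V_D$, and $w_D\in V\cap C$. If $D\subset D'$, then $P_{D'}\subset P_D$ and $V_D\subset V_{D'}$. Therefore $w_D$ is the projection of $w_{D'}$ to $V_D$, and $(w_D,w_{D'})=(w_D,w_D)$.

Let $\mathcal N$ be the simplicial complex of flags $D_0\subset\dots\subset D_j$ of faces. It is contractible by the nerve theorem. Sending a flag to $[w_{D_0},\dots,w_{D_j}]$, we get a $\Ga$-equivariant map $\mathcal N\to\HH(V)$. Since $\Ga$ acts freely on $\HH(V)$, it acts freely on $\mathcal N$, and the induced map of quotients is a homotopy equivalence. So $Z$ comes from a simplicial cycle in $\Ga\backslash\mathcal N$. The sequence attached to a flag satisfies \eqref{orth-eq}. It is an orthoscheme unless two consecutive terms coincide. Discarding these degenerate simplices is a chain map and does not change the homology class.
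\end{proof}

Let $U=V\oplus Fu$, where $(u,u)=\de$ is a positive integer so large that $\de+(w,w)\gg0$ for all vertices $w$ of the $\bw_\nu$. Let $\Ga$ act trivially on $u$. Define a $\Ga$-invariant function $\Phi\in\cS(U)$ by
$$\Phi(x+um)=\vp(x)\ \text{ for }m\in\OO^g,\qquad\Phi(x+um)=0\ \text{ otherwise}.$$
For a vertex $w$, or a $\Ga$-translate of one, put
$$\hat w=\frac{\de w+(w,w)u}{\de+(w,w)},\qquad\la(w)=\frac{\de\,(w,w)}{\de+(w,w)}.$$
For an orthoscheme $\bw$ with such vertices, \eqref{orth-eq} gives
$$(\hat w_i,\hat w_l)=(\hat w_i,u)=\la(w_i)\qquad\text{for }i\le l.$$
These are the relations \eqref{gram-eq}. The function $r\mapsto\de r/(\de+r)$ on $r>-\de$ is increasing, preserves signs and stays below $\de$. So the sequence $\la(\bw)=(\la(w_i))$ satisfies all the inequalities required of a $j$-sequence.

Now multiply $u$ and all the vertices by a positive integer $N$, keeping the function $\Phi$ on $U^g$ fixed. This multiplies each $\hat w$ by $N$, and multiplies $\de$ and each $\la(w)$ by $N^2$. The vertices lie in finitely many $\Ga$-orbits. So for sufficiently divisible $N$ the vector $u$ and all the $\hat w$ become adapted to $\Phi$. Then $\la(\bw)$ is a $j$-sequence, and $v_i\mapsto\hat w_i$, $u\mapsto u$ identifies $U_{\la(\bw)}$ with a subspace $U_\bw\subset U$. We set
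$$c(\bw)=\pi_{U_\bw}\Phi\in S_{\la(\bw)}\subset B_j.$$
Clearly $c(\ga\bw)=c(\bw)$ for $\ga\in\Ga$. By Lemma \ref{double-lem} and the transitivity of partial summation, $b_ic(\bw)=c(\partial_i\bw)$. Thus Lemma \ref{vor-lem} shows that
$$c=\sum_\nu n_\nu\,c(\bw_\nu)$$
satisfies $bc=0$ for all $\tau$. The complement of $U_{\bw_\nu}$ in $U$ is positive of dimension $k$. So $c$ is a universal Massey system of degree $k$.

Under our identification $V_{\la(\bw)}$ is the span $V_\bw$ of the $w_i$, and $c(\bw)$ restricts on $V_\bw^g$ to $\pi_{V_\bw}\vp$. The projection of $\hat w_i$ to $V$ is a positive multiple of $w_i$, so $\De_{\la(\bw)}$ is a reparametrization of $[w_0,\dots,w_g]$. Proposition \ref{main-prop} and \eqref{res-eq} now give
$$MP(c)_0=\sum_\nu n_\nu\int_{\bw_\nu}\theta_V(\vp)=\int_Z\theta_V(\vp).$$
For a finite sum of periods we use the same $\de$ and $N$ for all terms and add the resulting systems. \qed

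\subsection{Orbital integrals}

In this section $V$ is a nondegenerate quadratic space of dimension $g+1$ over a non-archimedean local field $K$ of characteristic $0$, and $G=\SO(V)$. We call $x\in V^g$ {\it regular} if $\det(x,x)\neq0$. Fix a smooth unitary character $\xi$ of $G$. For a $G$-space $\Omega$ let $M(\Omega)$ be the quotient of $C_c^\infty(\Omega)$ by the span of the functions $\xi(h)\,\psi\circ h-\psi$. The proof of the next lemma uses localization and Frobenius descent (\cite{Be}, 1.4 and 1.5), together with a homogeneity argument of the kind used in \cite{Ra}.

\begin{lem}\label{local-lem}
Let $\vp\in C_c^\infty(V^g)$. If $\int_G\vp(hx)\xi(h)\,dh=0$ for all regular $x$, then the class $[\vp]\in M(V^g)$ is zero.
\end{lem}

\begin{proof}
We use induction on $g$, the case $g=0$ being trivial. Let $\Omega_T=\{x:(x,x)=T\}$. By the localization principle, an element of $M(V^g)$ is zero if its image in every $M(\Omega_T)$ is zero.

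Suppose $T\neq0$ and $\Omega_T\neq\emptyset$. Using the action of $\GL_g(K)$ we may assume that $T=\operatorname{diag}(a,T')$ with $a\neq0$. Choose $x_1$ of norm $a$, and put $V'=x_1^\perp$ and $G'=\SO(V')$. By Witt's theorem $\Omega_T=G\times^{G'}\Omega'_{T'}$, where $\Omega'_{T'}\subset V'^{\,g-1}$ is defined in the same way. Both groups are unimodular, so Frobenius descent identifies $M(\Omega_T)$ with the space $M'(\Omega'_{T'})$ formed for $(G',\xi)$. It sends $\vp$ to the restriction of
$$\vp'(x')=\int_G\chi(h)\,\xi(h)\,\vp(h(x_1,x'))\,dh,\qquad x'\in V'^{\,g-1}.$$
Here $\chi\in C_c^\infty(G)$ is chosen so that $\int_{G'}\chi(hh')dh'=1$ whenever $hx_1$ is the first component of a point of $\operatorname{supp}\vp$. The orbital integral of $\vp'$ at a regular $x'$ equals that of $\vp$ at $(x_1,x')$. By induction, the image of $[\vp]$ in $M(\Omega_T)$ is zero.

It remains to treat $T=0$. The Weil representation of the double cover of $\SL_2(K)$ attached to the form $\tr(x,x)$ on $V^g$ commutes with $G$. So it acts smoothly on $M(V^g)$. Upper unipotent matrices act on each $M(\Omega_T)$ by scalars, and trivially for $T=0$. By the previous step and localization, they fix $[\vp]$. By smoothness so does some nontrivial lower unipotent matrix. These elements generate $\SL_2(K)$, so $[\vp]$ is fixed by a lift of $\operatorname{diag}(a,a^{-1})$ for any $a$. Take $|a|\neq1$. Then the operator $r_a\psi(x)=\psi(ax)$ multiplies $[\vp]$ by a scalar of absolute value $|a|^{-g(g+1)/2}$.

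We show that $r_a$ has no such eigenvalue on $M(\Omega_0)$. Stratify $\Omega_0$ by the $G$-orbit of the isotropic subspace $E$ spanned by $x$. This gives a finite $r_a$-stable filtration of $M(\Omega_0)$, whose graded pieces are quotients of the spaces $M$ of the strata. A stratum with $\dim E=j$ is fibered over $G/P$, where $P$ is the stabilizer of $E$. There is an element of $P$ acting by $a$ on $E$ and trivially on $E^\perp/E$. It acts on the fiber as multiplication by $a$, and the modulus character of $P$ takes the value $|a|^{j(g-j)}$ on it. By Frobenius descent, $r_a$ acts on the corresponding piece by a scalar of absolute value $|a|^{\pm j(g-j)}$. Since $j(g-j)<g(g+1)/2$, the image of $[\vp]$ in $M(\Omega_0)$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

In view of \eqref{obvious-eq}, we only need to prove the ``only if'' part.

\smallskip\noindent
{\it Step 1. Each series $\Theta_{V_i}(\vp_i)$ is zero.}
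First let $g=1$. Then $V_i$ is a quadratic extension $E$ of $F$, split at $\sigma_0$, with a multiple of the norm form. The series $\Theta_{V_i}(\vp_i)$ is a finite sum of theta lifts to $\SL_2$ of automorphic characters $\xi$ of the norm one torus. These characters have finite order, and their component at $\sigma_0$ is the sign character of $\R^*$. By the theory of dihedral forms (see \cite{LL}), the lift of $\xi$ is a Hecke eigenform at almost all places. Its Satake parameters in $\SO_3(\C)$ are those of the Artin representation
$$\chi_{E/F}\oplus\operatorname{Ind}_E^F\tilde\xi,\qquad\tilde\xi(y)=\xi(y/\bar y),$$
where $\chi_{E/F}$ is the quadratic character of $E$. Complex conjugation at $\sigma_0$ acts by $1$ on the first summand and by $-1$ on the second. So by Chebotarev's theorem the Hecke eigenvalues determine $E$, and we may assume that all the $V_i$ have the same $E$. Non-isometric multiples of one norm form represent disjoint subsets of $F^*$. This settles the case $g=1$.

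Now let $g\geq2$ and $T\gg0$. We show that the coefficient of $q^T$ in each series is zero. Applying an element of $\GL_g(F)$ to all the $\vp_i$, we may assume that $T=\operatorname{diag}(T',a)$ with $T'$ of size $g-1$. Consider only those $V_i$ that represent $T'$. By Witt's theorem, the complement of a representation of $T'$ in $V_i$ is a Lorentzian plane $V_i'$, well defined up to isometry, and these planes are pairwise non-isometric. Since $\Ga$ is cocompact, the representations $x'$ of $T'$ in a given lattice form finitely many $\Ga$-orbits. Summing over the last component of $x$ for each of these orbits, we see that the coefficients of $\Theta_{V_i}(\vp_i)$ at the matrices $\operatorname{diag}(T',a')$, $a'\gg0$, are the coefficients of a genus one series $\Theta_{V'_i}(\vp'_i)$. These series add up to zero, so each of them vanishes.

\smallskip\noindent
{\it Step 2. Fourier coefficients with prime determinant.}
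From now on we consider one space $V$ with $\Theta_V(\vp)=0$. Choose a finite set $\Sigma$ of finite places, containing those above $2$, with the following properties. The ring $R$ of $\Sigma$-integers is principal; $V$ contains a unimodular $R$-lattice $\La$ with an orthogonal basis; and $\vp$ is the product of the characteristic function of $\La^g$ with some $\vp_\Sigma\in C_c^\infty(V_\Sigma^g)$. Here $F_\Sigma=\prod_{v\in\Sigma}F_v$ and $V_\Sigma=V\otimes F_\Sigma$. Let $\SO^+(\La)=\Or(\La)\cap\SO^+(V)$. We take for $\Ga$ the intersection of $\SO^+(\La)$ with a small compact open subgroup of $\SO(V_\Sigma)$. For $x\in V_\Sigma^g$ regular at all places of $\Sigma$, put
$$I(x)=\sum_{\ga\in\Ga\backslash\Or(\La)}\eps(\ga)\,\vp_\Sigma(\ga x).$$
The group $\Or(V_\Sigma)$ acts properly on the regular set. So this sum is finite and $I$ is locally constant.

Define the cross product $y=y(x)$ of $x$ by $(y,v)=\det(x_1,\dots,x_g,v)$, the determinant being taken in a basis of $\La$. Then $y\perp x$, and $(y,y)$ is a unit of $R$ times $\det(x,x)$. If $x\in\La^g$, then $y\in\La$. Call $x\in\La^g$ {\it good} if $(x,x)\gg0$ and $\det(x,x)$ generates a prime ideal $\mathfrak p$ of $R$.

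We claim that $I(x)=0$ for good $x$. The lattice $\La_0$ spanned by $x$ and $y$ has discriminant group $(R/\mathfrak p)^2$. This is a nondegenerate quadratic plane in odd characteristic, and $\La/\La_0$ is an isotropic line in it. So there are exactly two unimodular lattices containing $\La_0$, and the reflection $r_y$ in $y$ interchanges them. Let $x'\in\La^g$ have the same Gram matrix as $x$. There are exactly two isometries $\ga$ and $\ga r_y$ taking $x$ to $x'$. Since $\ga y=\pm y(x')\in\La$, the lattice $\ga^{-1}\La$ contains $\La_0$. Hence exactly one of these two isometries lies in $\Or(\La)$. It follows that the coefficient of $q^{(x,x)}$ in $\Theta_V(\vp)$ is $\eps(x)I(x)/\vol X$, which proves the claim.

\smallskip\noindent
{\it Step 3. Good tuples are dense, so that $I=0$.}
Let $x_\Sigma\in V_\Sigma^g$ be regular. By weak approximation choose $y_1\in V\cap C$ close to $y(x_\Sigma)$. Choose $y_2\in\La$ of unit norm and not proportional to $y_1$. The plane spanned by $y_1$ and $y_2$ is anisotropic. So we can identify it with a quadratic extension $E$ of $F$ carrying the form $(y_2,y_2)N_{E/F}$, in such a way that $y_2=1$. The lattice $\La\cap E$ agrees with the maximal order of $E$ outside a finite set $\Sigma'$ of primes of $R$.

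Every ray class of $E$ contains infinitely many primes of degree one. Hence there is $y\in E$ that is close to $y_1$ at $\Sigma$, is close to $1$ at $\Sigma'$, has the same signs as $y_1$ at the real places, and generates a prime of degree one outside $\Sigma\cup\Sigma'$. Then $y\in\La\cap C$, and $(y,y)$ generates a prime of $R$. In particular $y$ is primitive, so $y^\perp\cap\La$ has a basis $x$ with $y(x)=y$. All the $\SL_g(R)$-translates of $x$ are good. They are dense in the set of tuples in $V_\Sigma^g$ with cross product $y$, because this set is one $\SL_g(F_\Sigma)$-orbit. The cross product is an open map on tuples of rank $g$. So, taking $y$ close enough to $y(x_\Sigma)$, we find good tuples arbitrarily close to $x_\Sigma$.

\smallskip\noindent
{\it Step 4. Conclusion.}
Let $\ga_1,\dots,\ga_m$ represent the cosets of $\SO^+(\La)$ in $\Or(\La)$, and put $\vp^\sharp=\sum_i\eps(\ga_i)\,\vp_\Sigma\circ\ga_i$. Let $H$ be the closure of $\SO^+(\La)$ in $\SO(V_\Sigma)$. Then $H$ is normal with compact abelian quotient. Indeed, for $g\ge2$ it contains the kernel of the spinor norm, by strong approximation. For $g=1$ the assertion follows from the compactness of the adelic quotient of an anisotropic torus.

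The integral $\int_H\vp^\sharp(hx)\,dh$ is a constant multiple of $I(x)$, so it vanishes for all regular $x$. Therefore all regular orbital integrals of $\vp^\sharp$ against any character $\xi$ of $\SO(V_\Sigma)/H$ vanish. By Lemma \ref{local-lem}, at each place of $\Sigma$ the orbital integrals embed the $\xi$-coinvariants into the space of functions on the regular set. The tensor product of these embeddings is injective, so $\vp^\sharp$ is zero in the $\xi$-coinvariants of $C_c^\infty(V_\Sigma^g)$.

The $H$-coinvariants form a smooth representation of a compact abelian group, so they are the direct sum of these $\xi$-coinvariants. By smoothness they also coincide with the $\SO^+(\La)$-coinvariants. Thus $\vp^\sharp$ is a sum of functions $\psi\circ\ga-\eps(\ga)\psi$ with $\ga\in\Or(\La)$. The same is evidently true for $\vp^\sharp-m\vp_\Sigma$, and hence for $\vp_\Sigma$. It remains to multiply by the $\Or(\La)$-invariant characteristic function of $\La^g$. \qed

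\begin{proof}[Proof of Corollary \ref{cor}]
A noncompact connected $g$-manifold has $H_g=0$, so $\KK_g$ is spanned by Kudla's series. The first assertion now follows from the three theorems. Anisotropic Lorentzian spaces exist in all dimensions if $F\neq\Q$. Over $\Q$ they exist in dimensions at most $4$, as the form $x_1^2+x_2^2+x_3^2-7x_4^2$ shows, and in no other dimension, by Meyer's theorem.

It remains to see that $\Theta_V\neq0$ for every anisotropic $V$. Fix $x$ with $(x,x)\gg0$, and let $\vp$ be the characteristic function of the coset of $x$ modulo $N$ times a fixed lattice. Every $x'$ in this coset with $(x',x')=(x,x)$ equals $\ga x$ for some $\ga\in\SO(V)$, and $\ga y(x)=y(x')$. Since $x$ and $y(x)$ form a basis of $V$, for sufficiently divisible $N$ all these $\ga$ lie in any prescribed congruence subgroup. A sufficiently small congruence subgroup has trivial spinor norm (see \cite{MR}), and so lies in $\SO^+(V)$. Then $\eps(x')=\eps(x)$ for all such $x'$, and the coefficient of $q^{(x,x)}$ in $\Theta_V(\vp)$ is nonzero.
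\end{proof}

\begin{thebibliography}{KM3}
\bibitem[BG]{BG} C.~Bavard, \'E.~Ghys, {\it Polygones du plan et poly\`edres hyperboliques}, Geom. Dedicata 43 (1992), 207--224.
\bibitem[Be]{Be} J.~Bernstein, {\it $P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984, 50--102.
\bibitem[Bo]{Bo} A.~Borel, {\it Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Birkh\"auser, 1981, 21--55.
\bibitem[Br]{Br} R.~Branchereau, {\it The Kudla--Millson form via the Mathai--Quillen formalism}, Canad. J. Math. 76 (2024).
\bibitem[E]{E} R.~Erez, {\it Matchings of theta lifts associated to non-trivial automorphic characters of odd orthogonal groups}, arXiv:2401.13469.
\bibitem[F]{F} K.~Fukaya, {\it Mirror symmetry of abelian varieties and multi-theta functions}, J. Algebraic Geom. 11 (2002), 393--512.
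\bibitem[FK]{FK} J.~Funke, S.~Kudla, {\it On some incomplete theta integrals}, Compositio Math. 155 (2019), 1711--1746.
\bibitem[FM]{FM} J.~Funke, J.~Millson, {\it Cycles in hyperbolic manifolds of non-compact type and Fourier coefficients of Siegel modular forms}, arXiv:math/0110288.
\bibitem[He]{He} E.~Hecke, {\it Zur Theorie der elliptischen Modulfunktionen}, Math. Ann. 97 (1927), 210--242.
\bibitem[K]{K} S.~Kudla, {\it Holomorphic Siegel modular forms associated to $\SO(n,1)$}, Math. Ann. 256 (1981), 517--534.
\bibitem[KM1]{KM1} S.~Kudla, J.~Millson, {\it Geodesic cycles and the Weil representation I}, Compositio Math. 45 (1982), 207--271.
\bibitem[KM2]{KM2} S.~Kudla, J.~Millson, {\it Tubes, cohomology with growth conditions and an application to the theta correspondence}, Canad. J. Math. 40 (1988), 1--37.
\bibitem[KM3]{KM3} S.~Kudla, J.~Millson, {\it Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990), 121--172.
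\bibitem[LL]{LL} J.-P.~Labesse, R.~Langlands, {\it $L$-indistinguishability for $\SL(2)$}, Canad. J. Math. 31 (1979), 726--785.
\bibitem[MR]{MR} J.~Millson, M.~S.~Raghunathan, {\it Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981), 103--123.
\bibitem[M]{M} D.~Mumford, {\it Abelian varieties}, Oxford University Press, 1970.
\bibitem[PP]{PP} V.~Pasol, A.~Polishchuk, {\it Universal triple Massey products on elliptic curves and Hecke's indefinite theta series}, arXiv:math/0408288.
\bibitem[P1]{P1} A.~Polishchuk, {\it Indefinite theta series of signature $(1,1)$ from the point of view of homological mirror symmetry}, arXiv:math/0003076.
\bibitem[P2]{P2} A.~Polishchuk, {\it A new look at Hecke's indefinite theta series}, arXiv:math/0012005.
\bibitem[P3]{P3} A.~Polishchuk, {\it Extensions of homogeneous coordinate rings to $A_\infty$-algebras}, arXiv:math/0302178.
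\bibitem[Ra]{Ra} S.~Rallis, {\it On the Howe duality conjecture}, Compositio Math. 51 (1984), 333--399.
\bibitem[Roe]{Roe} C.~Roehrig, {\it Siegel theta series for quadratic forms of signature $(m-1,1)$}, arXiv:2106.05703.
\bibitem[Rog]{Rog} C.~A.~Rogers, {\it The packing of equal spheres}, Proc. London Math. Soc. (3) 8 (1958), 609--620.
\end{thebibliography}

\end{document}
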